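# Convergence actions and the uniformization of laminations.

Claude

*Autonomous unpublished manuscript*

**Abstract:** We extend the convergence group theorem from groups to laminations. We show that a groupoid which acts on a bundle of topological circles, properly and cocompactly on triples, preserves a continuous family of Möbius structures. We likewise extend Markovic's theorem on quasisymmetric groups. The same method uniformizes compact laminations of any dimension whose leaves are only quasi-isometric to the hyperbolic plane, and solves the Nielsen realization problem for all compact hyperbolic surface laminations. The proofs require neither closed geodesics nor invariant measures, and do not use the corresponding theorems for groups.

**Classification AMS:** 30F60, 57R30, 20F65

## 1 - Introduction.

**1.1 - Selecting hyperbolic structures.** By Candel's theorem [5], each leafwise conformal class on a compact lamination by surfaces of hyperbolic type contains exactly one leafwise hyperbolic metric. Up to isotopy, these metrics form Sullivan's Teichmüller space [21]. Alvarez & Smith [1], completing the work of Deroin [7], showed that this space has infinite dimension unless the lamination is a finite union of closed surfaces.

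Hyperbolic structures on laminations are thus plentiful, and the difficulty lies in singling one out. For closed surfaces, two basic theorems do this. Nielsen realization selects a structure invariant under a given finite group of mapping classes. The convergence group theorem builds one from the topological dynamics of the circle at infinity alone. In this paper, we prove both for laminations.

**1.2 - Previous results.** Let $S$ denote the ideal boundary of $\mathbb H^2$, and let $G=\mathrm{PGL}(2,\mathbb R)$ denote the group of isometries of $\mathbb H^2$.

**Theorem 1.1, Tukia [23], Gabai [10], Casson & Jungreis [6]**

*A group of homeomorphisms of the circle which acts properly discontinuously on triples of distinct points is conjugate to a discrete subgroup of $G$.*

Markovic [17], following Hinkkanen [14], proved that every uniformly quasisymmetric group is quasisymmetrically conjugate into $G$. The Nielsen realization problem was solved by Kerckhoff [15] for closed surfaces, and by Markovic & Šarić [18] for baseleaf preserving mapping classes of the universal solenoid.

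These proofs rely on the elements of a group, on a finite total length, or on the homogeneity of the solenoid. A general lamination may have only simply connected leaves and no invariant transverse measure. Furthermore, any choices made in its leaves must be made continuously. We know of no earlier version of these theorems in this generality.

**1.3 - Main results.** All groupoids will be second countable, locally compact and Hausdorff, with a continuous Haar system (see [20]). In particular, their source maps are open. Examples are given by locally compact groups, by their actions, and by étale groupoids.

Let $\mathcal G$ be a groupoid with unit space $Z$, acting continuously on a locally trivial bundle $E\to Z$ of topological circles. Let $\Theta\to Z$ be the bundle of ordered triples of distinct points of the fibres. We call the action a *convergence action* whenever $\mathcal G$ acts properly on $\Theta$, and we call it *cocompact* whenever some compact subset of $\Theta$ meets every orbit. The model is the action of leafwise paths on the circles at infinity of a compact hyperbolic surface lamination.

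A *Möbius structure* on $E_z$ is a $G$-orbit of homeomorphisms $E_z\to S$, called its *coordinates*. A family of Möbius structures is *continuous* whenever $E$ has local trivializations by coordinates. Our main result is

**Theorem 1.2**

*Every cocompact convergence action of a groupoid on a circle bundle preserves a continuous family of Möbius structures.*

When $\mathcal G$ is étale with torsion-free isotropy groups, the action thus arises from a compact hyperbolic surface lamination (see Section 4.3). When $Z$ is a point, we recover the cocompact case of Theorem 1.1, including that of triangle groups. Cocompactness may be replaced by a bound on distortion.

**Theorem 1.3**

*Let $\rho:\mathcal G\to\mathrm{Homeo}(S)$ be a continuous cocycle of $K$-quasisymmetric maps which defines a convergence action on $Z\times S$. There exists a continuous family $(f_z)_{z\in Z}$ of $K'$-quasisymmetric maps, where $K'$ only depends on $K$, such that $f_{z'}\circ\rho(g)\circ f_z^{-1}\in G$ for every arrow $g$ from $z$ to $z'$.*

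The closure of a uniformly quasisymmetric group is locally compact and acts properly on triples, so that this contains the theorem of Hinkkanen and Markovic. We do not treat convergence actions which are neither cocompact nor uniformly quasisymmetric.

Next, uniformization only requires the leaves to be hyperbolic surfaces on the large scale. We say that a lamination has *no vanishing cycles* whenever every leafwise loop which is a uniform limit of leafwise contractible loops is itself contractible in its leaf. This is automatic if the leaves are simply connected.

**Theorem 1.4**

*Let $X$ be a compact riemannian lamination, of any dimension, with no vanishing cycles. Suppose that the universal covers $\tilde\Sigma$ of its leaves are uniformly quasi-isometric to $\mathbb H^2$. Then there exist continuous, uniform quasi-isometries $U:\tilde\Sigma\to\mathbb H^2$ which are equivariant under representations $\pi_1(\Sigma)\to G$ and which, up to composition with elements of $G$, vary continuously with the leaf.*

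*If the groups $\pi_1(\Sigma)$ are torsion-free, then these maps are the lifts of a continuous map from $X$ to a compact hyperbolic surface lamination which induces a bijection between leaves.*

Finally, the *mapping class group* of a lamination is the group of its leafwise diffeomorphisms, which may permute the leaves, modulo those which are isotopic to the identity along the leaves.

**Theorem 1.5**

*Let $X$ be a compact hyperbolic surface lamination. Every finite subgroup of the mapping class group of $X$ lifts isomorphically to a group of isometries of some leafwise hyperbolic metric. In particular, it fixes a point of Teichmüller space.*

**1.4 - Earthquakes and harmonic currents.** All four results follow from Theorem 3.1, which assigns a canonical Möbius structure to the boundary of any weighted space resembling $\mathbb H^2$ on the large scale. This is done in two steps.

First, the harmonic functions of such a space define a geodesic current on its boundary. This is the measure appearing in the formula of Douglas, Naïm [19] and Doob [8] for the Dirichlet integral. It has been used for random walks on Fuchsian groups, for example in [16]. We show that it satisfies uniform bounds without any group action.

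Second, we look for the hyperbolic structure in which this current is shortest. This idea is Kerckhoff's [15], and was developed for currents on closed surfaces by Hensel & Sapir [13]. Here the length is infinite, but its first variation still makes sense. For a vector field $V$ on $S=\mathbb R\cup\{\infty\}$, denote
$$\lambda_V(a,b):=2\,\frac{V(b)-V(a)}{b-a}-V'(a)-V'(b).\tag{1}$$
We call a current *balanced* whenever $\lambda_V$ has integral zero for every smooth $V$. We show that the harmonic current is balanced in exactly one Möbius structure. Both deformations studied in [1] have their counterparts in the proof. Uniqueness rests on Wolpert's cosine formula [25] for earthquakes and on Kerckhoff's monotonicity of angles. The a priori estimate needed for existence is an analogue of the fact that grafting shortens disjoint geodesics.

## 2 - Analytic preliminaries.

**2.1 - Geodesic currents.** We view $S$ both as $\mathbb R\cup\{\infty\}$ and as the boundary of the disk model, whose centre we denote by $o$. Let $d_S$ denote the Euclidean distance on the unit circle, and let $B_r(p)$ denote the closed hyperbolic ball of radius $r$ about $p$.

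A *current* is a symmetric Radon measure on the complement of the diagonal in $S\times S$ (see [2] and [3]). A *box* is a product $Q$ of two disjoint, non-trivial, closed arcs. Its *dual* $Q^\perp$ is the product of the closures of the two complementary arcs. The *Liouville current* $L:=da\,db/(a-b)^2$ classifies boxes up to the action of $G$, and satisfies $e^{-L(Q)}+e^{-L(Q^\perp)}=1$.

A box is *standard* whenever $L(Q)=\log 2$. Let $\|\mu\|$ denote the supremum of $\mu(Q)$ over all standard boxes. Since one of $Q$ and $Q^\perp$ is always contained in a standard box,
$$\min(\mu(Q),\mu(Q^\perp))\le\|\mu\|.\tag{2}$$
We call $\mu$ *bounded* whenever $\|\mu\|<\infty$. We call it *uniform* whenever, in addition, for all $\epsilon>0$, the interiors of the boxes with $L(Q)\ge\epsilon$ have $\mu$-measure at least some $c(\epsilon)>0$.

A homeomorphism $f$ of $S$ is *$K$-quasisymmetric* whenever $L(f(Q))\le K$ for every standard box $Q$. The *normalization* of a homeomorphism $f$ is the map $A\circ f$, with $A\in G$, which fixes $0$, $1$ and $\infty$. Recall that normalized $K$-quasisymmetric maps form a compact subset of $\mathrm{Homeo}(S)$. Inverses and compositions of quasisymmetric maps, and boundary values of quasi-isometries, are quasisymmetric with controlled constants.

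We also use two results of Douady & Earle [9]. First, every non-atomic probability measure $\omega$ on $S$ has a *barycentre* $\mathrm{bar}(\omega)\in\mathbb H^2$, which is $G$-equivariant and weakly continuous. Second, every $K$-quasisymmetric map $f$ extends to a diffeomorphism $\hat f$ of $\mathbb H^2$ whose bilipschitz constant only depends on $K$. This extension commutes with composition by $G$ on either side, and depends continuously on $f$ in the $C^\infty_{\mathrm{loc}}$ sense.

**2.2 - Networks.** Let $r\ge1$ and $\Lambda>4r$. A *network* of type $(r,\Lambda)$ is a quadruple $(M,m,k,q)$, where $M$ is a locally compact, separable, metrizable space, $m$ is a Radon measure on $M$, $k:M\times M\to[0,1]$ is continuous and symmetric, $q:M\to\mathbb H^2$ is continuous and proper, and

(N1) $1/\Lambda\le m(M_p)\le\Lambda$ for all $p\in\mathbb H^2$, where $M_p:=q^{-1}(B_r(p))$; and

(N2) $k(x,y)=1$ if $d(qx,qy)\le4r$, and $k(x,y)=0$ if $d(qx,qy)\ge\Lambda$.

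The letters $c$ and $C$ will denote positive constants which only depend on the type, with any further dependence shown by subscripts. Define
$$D(F):=\frac12\iint k(x,y)(F(x)-F(y))^2\,dm\,dm,\qquad AF(x):=\int k(x,y)(F(x)-F(y))\,dm(y).$$
We call $D(F)$ the *energy* of $F$. The associated bilinear form satisfies $D(F,W)=\langle AF,W\rangle$ whenever $D(F)<\infty$ and $W\in L^2:=L^2(m)$.

**Lemma 2.1**

*For all $F\in L^2$, we have $c\|F\|^2\le D(F)\le C\|F\|^2$.*

**Proof:** The upper bound holds because $\int k(x,\cdot)dm\le C$. For the lower bound, let $\bar F(p)$ be the mean of $F$ over $M_p$. By Jensen's inequality, when $d(p,p')\le r$,
$$\int_{M_p}(F-\bar F(p))^2dm+(\bar F(p)-\bar F(p'))^2\le C\iint_{M_p\times M}k(x,y)(F(x)-F(y))^2\,dm\,dm.$$
The integral of the right-hand side over all such pairs $(p,p')$ is at most $CD(F)$. Since $\mathbb H^2$ is non-amenable, averaging over balls of radius $r$ has norm less than $1$ on $L^2(\mathbb H^2)$. The second term therefore yields $\|\bar F\|^2\le CD(F)$, and the first then yields $\|F\|^2\le CD(F)$. $\square$

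The map $q$ defines a compactification $M\cup S$. Let $\mathcal D$ be the space of continuous functions on $M\cup S$ of finite energy, and let $\mathcal E$ be the space of their restrictions to $S$. Both are lattices. If $F\in\mathcal D$ vanishes on $S$, then $F\in L^2$, as we see by applying Lemma 2.1 to $(|F|-\epsilon)_+$ and letting $\epsilon$ tend to zero.

Given $u\in\mathcal E$ with extension $F\in\mathcal D$, the affine space $F+L^2$ thus only depends on $u$. By Lemma 2.1, it contains a unique element $Hu$ of least energy, characterized by $D(Hu,W)=0$ for all $W\in L^2$. It follows that
$$\|Hu-F\|^2\le CD(Hu-F)\le CD(F),\tag{3}$$
and that, almost everywhere,
$$Hu(x)=\frac{\int k(x,\cdot)Hu\,dm}{\int k(x,\cdot)\,dm}.\tag{4}$$
We use (4) to define $Hu$ everywhere as a continuous function. If $u\ge0$, then $Hu\ge0$, since $|Hu|$ is a competitor with no greater energy.

If $\tilde u$ is a Lipschitz function on the closed Euclidean disk, then $F:=\tilde u\circ q$ satisfies
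$$|F(x)-F(y)|\le C_{\tilde u}\,e^{-d(o,qx)}\quad\text{whenever }k(x,y)\ne0.\tag{5}$$
Since $m(q^{-1}B_R(o))\le Ce^R$, it follows that $D(F)\le C_{\tilde u}$. Thus $\mathcal E$ contains all Lipschitz functions. As $H$ is positive and $H1=1$, there exist probability measures $\omega_x$ on $S$, depending continuously on $x$, such that $Hu(x)=\int u\,d\omega_x$. We call them the *harmonic measures* of the network.

**Lemma 2.2**

*There exists a unique current $\mu$ such that, for all $u,v\in\mathcal E$ with disjoint supports,*
$$\int u(a)v(b)\,d\mu(a,b)=-D(Hu,Hv).\tag{6}$$
*This current is uniform, with constants which only depend on the type.*

We call $\mu$ the *harmonic current* of the network.

**Proof:** Suppose that $u,v\ge0$, and denote $W:=\min(Hu,Hv)$. Since $\min(u,v)=0$, we have $W\in L^2$. Since $|Hu-Hv|=Hu+Hv-2W$,
$$D(Hu+Hv)+4D(W)=D(|Hu-Hv|)\le D(Hu-Hv),$$
so that
$$-D(Hu,Hv)\ge D(W)\ge c\|W\|^2.\tag{7}$$
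For disjoint open arcs $I$ and $J$, the right-hand side of (6) thus extends to a positive bilinear form on $C_c(I)\times C_c(J)$. Such a form is given by a unique Radon measure on $I\times J$, and these measures combine to yield $\mu$.

Composing $q$ with an element of $G$ preserves the type and transports $\mu$. To prove uniformity, it thus suffices to bound (6) above and below for fixed non-negative Lipschitz functions $u$ and $v$ with maximum equal to $1$. The upper bound follows from (5).

For the lower bound, let $\tilde u$ be a Lipschitz extension of $u$, and choose an infinite sequence of disjoint balls $B_r(p_i)$ over which $\tilde u\ge1/2$. By (3), there exists $i\le C_u$ such that the mean of $Hu$ over $M_{p_i}$ is at least $1/4$. By (4), when $d(p,p')\le2r$, the infimum of $Hu$ over $M_{p'}$ is at least $c$ times its mean over $M_p$. Thus $Hu\ge c_u$ over $M_o$. Likewise $Hv\ge c_v$ over $M_o$, and the result follows by (7). $\square$

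**Lemma 2.3**

*If $q(x)=o$, then every arc of length $\epsilon\le c$ has $\omega_x$-measure at most $C/\sqrt{\log(1/\epsilon)}$.*

**Proof:** Let $\xi$ be a point of the arc, let $\epsilon_0$ be the Euclidean distance from $B_\Lambda(o)$ to $S$, and denote $T:=\log(\epsilon_0/\epsilon)$. Define
$$\tilde u(\zeta):=\min\big(1,\ T^{-1}\log_+(\epsilon_0/|\zeta-\xi|)\big).$$
The oscillation of $\tilde u$ over $B_\Lambda(\zeta)$ is at most $C(1-|\zeta|)/(T|\zeta-\xi|)$, and vanishes when $|\zeta-\xi|\le c\epsilon$. Integrating its square yields $D(\tilde u\circ q)\le C/T$. Since $\tilde u\circ q$ vanishes wherever $k(x,\cdot)\neq0$, it follows by (3) and (4) that $Hu(x)\le C/\sqrt T$, where $u:=\tilde u|_S$. Since $u=1$ over the arc, the result follows. $\square$

**2.3 - Naturality and convergence.** The map $q$ only plays an auxiliary role.

**Lemma 2.4**

*If $(M,m,k,q)$ and $(M,m,k,q')$ are networks, then $q'$ lies at bounded distance from $\phi\circ q$ for some quasi-isometry $\phi$ of $\mathbb H^2$. If $h$ is the boundary value of $\phi$, then $\mu'=h_*\mu$ and $\omega'_x=h_*\omega_x$.*

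**Proof:** If $d(qx,qy)\le4r$, then $k(x,y)=1$, so that $d(q'x,q'y)$ is bounded. As $q(M)$ is $r$-dense, subdividing geodesics shows that $d(q'x,q'y)$ is bounded by an affine function of $d(qx,qy)$. The first assertion follows by symmetry. The map $h$ then identifies the two compactifications of $M$, which proves the second. $\square$

We say that a sequence $(M_n,m_n,k_n,q_n)$ of networks of a fixed type *converges* to a network $(M,m,k,q)$ whenever there exist open embeddings $j_n$ into $M_n$ of open sets exhausting $M$ such that

(C1) $q_n\circ j_n\to q$ and $k_n\circ(j_n\times j_n)\to k$ locally uniformly;

(C2) $j_n^*m_n\to m$ weakly; and

(C3) for every ball $B$, there is a compact subset of $M$ whose image under $j_n$ contains $q_n^{-1}(B)$ for large $n$.

**Lemma 2.5**

*Under these conditions, $\mu_n\to\mu$ weakly. Furthermore, if $x_n\to x$ in $M$, then the harmonic measure of $M_n$ at $j_n(x_n)$ converges weakly to $\omega_x$.*

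**Proof:** By polarization, it suffices to show that $D_n(H_nu)\to D(Hu)$ and $H_nu(j_nx_n)\to Hu(x)$ for Lipschitz $u$. Denote $F_n:=\tilde u\circ q_n$ and $b_n:=A_nF_n$. By (5), the $L^2$ norms of the $b_n$ are bounded, and
$$H_nu=F_n-A_n^{-1}b_n,\qquad D_n(H_nu)=D_n(F_n)-\langle A_n^{-1}b_n,b_n\rangle.$$
By Lemma 2.1, the spectra of the self-adjoint operators $A_n$ and $A$ lie in a fixed compact subset of $]0,\infty[$. We may therefore replace $A_n^{-1}$ by a fixed polynomial in $A_n$, both in the energy and on the right-hand side of (4), at the cost of a uniformly small error.

By induction on $i$, the functions $(A_n^ib_n)\circ j_n$ converge locally uniformly to $A^ib$, and $|A_n^ib_n|\le C_{\tilde u,i}\,e^{-d(o,q_n(\cdot))}$. This bound and (5) show that the points lying over the complement of a large ball contribute uniformly little to each integral. The remaining contributions converge by (C1), (C2) and (C3). $\square$

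## 3 - Balanced currents and earthquakes.

**3.1 - Balanced currents.** The function $\lambda_V$ defined in (1) is minus the logarithmic derivative of $L$ along the flow of $V$. It is therefore given by the same formula in every projective coordinate, and vanishes when $V$ lies in the Lie algebra of $G$. We compute that
$$V(x)=\frac1{x-z}\quad\Longrightarrow\quad\lambda_V(a,b)=\frac{(a-b)^2}{(z-a)^2(z-b)^2}.\tag{8}$$

Let $V$ be $C^1$ on $S$, and smooth on each of finitely many closed arcs which cover $S$. By Taylor's formula, $\lambda_V=O(d_S(a,b)^2)$, unless the shorter arc from $a$ to $b$ contains a break point, in which case $\lambda_V=O(d_S(a,b))$. The pairs with $d_S(a,b)\in[2^{-j-1},2^{-j}]$ are covered by $O(2^j)$ standard boxes, and those whose shorter arc contains a given point are covered by $O(1)$ standard boxes. Thus
$$\int_{d_S(a,b)\le\epsilon}|\lambda_V|\,d\mu\le C_V\,\epsilon\,\|\mu\|,\tag{9}$$
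where, for smooth $V$, the constant is a multiple of its $C^3$ norm.

A bounded current $\mu$ is said to be *balanced* whenever $\int\lambda_V\,d\mu=0$ for every smooth $V$. This property is $G$-invariant. By (9), it passes to weak limits of sequences with bounded norms.

The same identity then holds for every piecewise smooth $C^1$ field $V$ as above. Indeed, let $V_\theta$ be its rotation through the angle $\theta$. The function $\theta\mapsto\int\lambda_{V_\theta}d\mu$ is continuous by (9), and its integral against every smooth function vanishes.

In this section, we show

**Theorem 3.1**

*Let $(M,m,k,q)$ be a network with harmonic current $\mu$. There exists a quasisymmetric map $f$, unique up to postcomposition by $G$, such that $f_*\mu$ is balanced. Define $U:M\to\mathbb H^2$ by $U(x):=\mathrm{bar}(f_*\omega_x)$. Then*

*(1) $f$ is $C$-quasisymmetric, $U$ is continuous, and $d(U,\hat f\circ q)\le C$;*

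*(2) if $q$ is replaced by $q'$ as in Lemma 2.4, then $f$ is replaced by $f\circ h^{-1}$ and $U$ is unchanged; and*

*(3) if a sequence of networks converges to $(M,m,k,q)$, and if $f_n$ and $f$ are normalized, then $f_n\to f$ uniformly and $U_n\circ j_n\to U$ locally uniformly.*

Theorem 3.1 will be proven in Section 3.3. We begin with the a priori estimate.

**Lemma 3.2**

*There exists a universal constant $C_0$ such that every balanced current $\nu$ satisfies*
$$\|\nu\|\le C_0\sup_Q\min(\nu(Q),\nu(Q^\perp)),\tag{10}$$
*where $Q$ varies over all boxes.*

**Proof:** Suppose the contrary. There then exist balanced currents $\nu_n$ of unit norm for which the supremum tends to zero. Using $G$, we may suppose that they give mass at least $1/2$ to a fixed standard box. A subsequence converges to a non-zero balanced current $\nu$.

No two geodesics of the support of $\nu$ cross, for otherwise they would lie in the interiors of two dual boxes. We may thus suppose that none of them crosses the geodesic from $0$ to $\infty$. Consider the field
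$$V(x):=\frac{x|x|}{1+|x|}.$$
In the coordinate $y=1/x$ it is given by $-y/(1+|y|)$, so that it is $C^1$ and piecewise smooth on $S$. Over $[0,\infty]$ it equals $x-1+1/(x+1)$. By (8), $\lambda_V(a,b)>0$ whenever $a$ and $b$ both lie in this closed arc. By symmetry, the same holds for $[-\infty,0]$. Thus $\int\lambda_V\,d\nu>0$, which is absurd. $\square$

**Corollary 3.3**

*If $\mu$ is uniform, $f$ is quasisymmetric and $f_*\mu$ is balanced, then $f$ is $K$-quasisymmetric, where $K$ only depends on the constants of $\mu$.*

**Proof:** The right-hand side of (10) is invariant under all homeomorphisms, so that $\|f_*\mu\|\le C_0\|\mu\|$ by (2). If $Q$ is standard, then $f^{-1}(Q)$ contains $\lfloor L(f^{-1}Q)/\log2\rfloor$ standard boxes with disjoint interiors. Since $\mu$ is uniform, this bounds $L(f^{-1}Q)$. $\square$

**3.2 - Earthquakes and uniqueness.** By Thurston's theorem [22], every orientation preserving homeomorphism $f$ of $S$ is the boundary value of a left earthquake. Normalize this earthquake to be the identity on one stratum. Then $f$ fixes the two end points of some geodesic, and moves all other points weakly in the same direction. Thus, upon composing on both sides with elements of $G$, we may suppose of any homeomorphism $f$ of $S$ that
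$$f(0)=0,\qquad f(\infty)=\infty,\qquad f(x)\ge x\ \text{ for all }x\in\mathbb R.\tag{11}$$

**Lemma 3.4**

*Let $\mu$ be a uniform, balanced current and let $f$ be quasisymmetric. If $f_*\mu$ is balanced, then $f\in G$.*

**Proof:** We suppose that (11) holds, and show that $f$ is the identity. For $x>0$, we have $|f(-x)|\le x$. By quasisymmetry, $x\le f(x)\le Kx$ for some $K$ and all $x>0$. The maps $f_t(x):=f(tx)/t$, for $t>0$, thus form a relatively compact subset of $\mathrm{Homeo}(S)$. Let $\mu_t$ be the image of $\mu$ under $x\mapsto x/t$. The norms of $\mu_t$ and $(f_t)_*\mu_t$ are finite and independent of $t$.

We integrate over pairs $-\infty<a<b\le\infty$, on which $f$ acts diagonally. Denote
$$\kappa(a,b):=\frac{a+b}{b-a},\qquad\kappa(a,\infty):=1,\qquad\Omega:=\{a\le0<b\},\qquad\delta:=\kappa\circ f-\kappa.$$
For $a<0<b<\infty$, $\kappa$ is the cosine of the angle at which the geodesic $(a,b)$ crosses $(0,\infty)$, and is strictly increasing in $b/|a|$. By (11), $\delta\ge0$ at such a pair, with equality only when $f$ fixes both $a$ and $b$. Over the rest of $\Omega$, $\delta$ vanishes.

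Let $\sigma$ be a smooth, non-decreasing function equal to $0$ over $]-\infty,1]$ and to $1$ over $[2,\infty]$. For $0<s<t$, the field $V(x):=x(\sigma(x/s)-\sigma(x/t))$ is smooth, and
$$\lambda_V(a,b)=P(a/s,b/s)-P(a/t,b/t),$$
where
$$P(a,b):=\kappa(a,b)(\sigma(b)-\sigma(a))-a\sigma'(a)-b\sigma'(b).$$
Define $P_0$ by $P=\mathbf 1_\Omega\,\kappa\,\sigma(b)+P_0$. Then $P_0$ vanishes over $\{b\le0\}$, equals $-b\sigma'(b)$ over $\Omega$, and equals $P$ over $\{a>0\}$. It is uniformly continuous with respect to $d_S$ over each of these three sets, each of which is preserved by $f_t$. Furthermore, $P_0=O(d_S(a,b)^2)$, so that it satisfies (9).

Since both currents are balanced, $\int(\lambda_V\circ f-\lambda_V)d\mu=0$. Rearranging this yields
$$\int_\Omega\delta\cdot\big(\sigma(b/s)-\sigma(b/t)\big)\,d\mu=e(t)-e(s),\tag{12}$$
where
$$e(t):=\int(P_0\circ f_t-P_0)\,d\mu_t+\int_\Omega(\kappa\circ f_t)\cdot\big(\sigma(f_t(b))-\sigma(b)\big)\,d\mu_t.$$
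The second integrand is bounded by $1$ and is supported in the box $[-\infty,0]\times[1/K,2]$. It follows from this and the properties of $P_0$ that $e$ is bounded, and that $e(t_n)\to0$ whenever $f_{t_n}\to\mathrm{Id}$. Letting $s\to0$ and $t\to\infty$ in (12), we obtain, by monotone convergence,
$$\int_\Omega\delta\,d\mu<\infty.\tag{13}$$

We claim that $f_t\to\mathrm{Id}$ as $t$ tends to $0$ or to $\infty$. Otherwise $f_{t_n}\to h\ne\mathrm{Id}$ along some such sequence. Since $h$ satisfies (11), there exist $\epsilon>0$ and a box $Q\subseteq\,]-\infty,0[\,\times\,]0,\infty[$ over which $\kappa\circ h-\kappa\ge2\epsilon$. For large $n$, $\delta\ge\epsilon$ over $t_nQ$. Infinitely many of these boxes are pairwise disjoint, and their measures are bounded below because $\mu$ is uniform. This contradicts (13), and proves the claim.

Thus $e(t)\to0$ at both ends, and (12) now yields $\int_\Omega\delta\,d\mu=0$. Since $\mu$ has full support, $\delta$ vanishes identically over $\Omega$, and $f=\mathrm{Id}$. $\square$

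**3.3 - Approximation by closed surfaces.** Existence follows from the periodic case.

**Lemma 3.5**

*Let $\mu$ be a current of full support which is invariant under the group $\Gamma$ of a closed, oriented hyperbolic surface. There exists a quasisymmetric map $f$ such that $f_*\mu$ is balanced.*

**Proof:** Points of the Teichmüller space of $\Gamma$ are represented by quasisymmetric maps $f$ which conjugate $\Gamma$ into $G$. By [2], the length of $\mu$ attains a minimum over this space (see also Proposition 2.1 of [13]).

When $\mu$ is a weighted multicurve, Gardiner's formula [11] states that the differential of its length at $f$ is represented by a constant multiple of the quadratic differential
$$\left(\int\frac{(a-b)^2}{(z-a)^2(z-b)^2}\,d(f_*\mu)(a,b)\right)dz^2.\tag{14}$$
Weighted multicurves are dense among $\Gamma$-invariant currents, and length is continuous [2]. Along a convergent sequence of such currents, the norms are bounded by cocompactness, so that (14) converges locally uniformly in $f$ by (9). The formula thus holds for all $\Gamma$-invariant currents, and (14) vanishes at the minimum.

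We now work in the disk model, and expand (8) in powers of $z$. This shows that $\int\lambda_V\,d(f_*\mu)=0$ for $V=e^{-in\theta}\partial_\theta$ and all $n\ge2$. The real and imaginary parts of these fields, together with the Lie algebra of $G$, span a dense subspace of the smooth fields, and the result follows. $\square$

**Proof of Theorem 3.1:** Quasisymmetric maps preserve the class of uniform currents. Uniqueness therefore follows from Lemmas 2.2 and 3.4.

To prove existence, given $R>2r$, choose a closed, oriented surface $\mathbb H^2/\Gamma$ with injectivity radius greater than $R+r$. Let $O$ be the open ball of radius $R-2r$ about $o$, and define
$$M_R:=\big(\Gamma\times q^{-1}(B_R(o))\big)\sqcup\big(\mathbb H^2\setminus\Gamma O\big).$$
Map the first part to $\mathbb H^2$ by $(\gamma,x)\mapsto\gamma q(x)$, and the second by inclusion. Furnish them with $m$ and with hyperbolic area respectively. For pairs in the same copy of $q^{-1}(B_R(o))$, use the kernel $k$. For all other pairs, use a fixed continuous function of the distance in $\mathbb H^2$ which satisfies (N2).

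Every ball of radius $r$ either lies in a translate of $B_R(o)$ or avoids $\Gamma O$. We thus obtain networks whose type is independent of $R$, and which converge to $(M,m,k,q)$ as $R\to\infty$. Their harmonic currents $\mu_R$ are $\Gamma$-invariant. By Lemma 3.5 and Corollary 3.3, there exist normalized $C$-quasisymmetric maps $f_R$ such that $(f_R)_*\mu_R$ is balanced. Let $f$ be a limit of these maps. By Lemma 2.5, $f_*\mu$ is balanced.

Item (2) follows from Lemma 2.4. To complete the proof of Item (1), we may suppose by equivariance that $q(x)=o$ and that $f$ is normalized. By Lemma 2.3, $f_*\omega_x$ then lies in a fixed compact set of non-atomic measures. Its barycentre and $\hat f(o)$ thus both lie at bounded distance from $o$. Continuity of $U$ follows from that of $x\mapsto\omega_x$.

Finally, in Item (3), every limit $f'$ of $(f_n)$ is normalized and quasisymmetric, and $f'_*\mu$ is balanced by Lemma 2.5. Thus $f'=f$. Convergence of $U_n\circ j_n$ now follows from Lemma 2.5 and the continuity of the barycentre. $\square$

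## 4 - Convergence actions and laminations.

**4.1 - Quasisymmetric structures.** Let $E\to Z$ be a circle bundle. A *$K$-quasisymmetric structure* $\Psi$ on $E$ assigns to each $z$ a non-empty, $G$-invariant set $\Psi_z$ of homeomorphisms $E_z\to S$ such that

(Q1) $\psi'\circ\psi^{-1}$ is $K$-quasisymmetric for all $\psi,\psi'\in\Psi_z$; and

(Q2) if $\theta_n\in\Theta_{z_n}$ converges to $\theta\in\Theta_z$, and if $\psi_n\in\Psi_{z_n}$ sends $\theta_n$ to $(0,1,\infty)$, then a subsequence of $(\psi_n)$ converges uniformly, in a local trivialization, to an element of $\Psi_z$.

For $\psi\in\Psi_z$, let $q_\psi:\Theta_z\to\mathbb H^2$ send $\theta$ to the centre of the ideal triangle $\psi(\theta)$. This map is continuous, proper and surjective. If $h=\psi'\circ\psi^{-1}$, then, by compactness, the distance from $q_{\psi'}$ to $\hat h\circ q_\psi$ is bounded in terms of $K$.

A family $(m_z)$ of Radon measures on the fibres of $\Theta$ is *continuous* whenever $\int\phi\,dm_z$ is continuous in $z$ for all $\phi\in C_c(\Theta)$.

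**Lemma 4.1**

*Let $(m_z)$ be a continuous family of measures and let $k$ be a continuous function on $\Theta\times_Z\Theta$. Suppose that $(\Theta_z,m_z,k,q_\psi)$ is a network of a fixed type for all $z$ and all $\psi\in\Psi_z$, and let $f_\psi$ be the map given by Theorem 3.1. Then the maps $f_\psi\circ\psi$ are the coordinates of a continuous family of Möbius structures. This family is preserved by every homeomorphism between fibres which preserves $\Psi$, $m$ and $k$.*

**Proof:** By Item (2) of Theorem 3.1, the structure on $E_z$ does not depend on $\psi$, and the last assertion follows. Suppose that $z_n\to z$. Trivialize $E$ near $z$, and choose $\psi_n\in\Psi_{z_n}$ sending a fixed triple to $(0,1,\infty)$. By (Q2), every subsequence has a further subsequence converging to some $\psi\in\Psi_z$. The corresponding networks converge, with $j_n=\mathrm{Id}$. By Item (3) of Theorem 3.1, $f_{\psi_n}\circ\psi_n$ converges to the coordinate of $E_z$ which sends this triple to $(0,1,\infty)$. $\square$

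**Lemma 4.2**

*A convergence action which preserves a $K$-quasisymmetric structure $\Psi$ also preserves a continuous family of Möbius structures. Their coordinates differ from the elements of $\Psi$ by $K'$-quasisymmetric maps, where $K'$ only depends on $K$.*

**Proof:** By Lemma 4.1, it suffices to construct $\mathcal G$-invariant $m$ and $k$ with a type which only depends on $K$. Since the action is proper, the quotients of $\Theta$ and $\Theta\times_Z\Theta$ are locally compact, second countable and Hausdorff, and the quotient maps are open.

We first construct kernels. Let $d^-(\theta,\theta')$ and $d^+(\theta,\theta')$ be the infimum and the supremum of $d(q_\psi\theta,q_\psi\theta')$ over $\psi\in\Psi_z$. By (Q2), the invariant sets $\{d^-\le R\}$ and $\{d^+\ge R'\}$ are closed, and the first projects properly to $\Theta$. By (Q1), they are disjoint for some $R'$ depending only on $R$ and $K$. Urysohn's lemma, applied in the quotient, yields an invariant, continuous, symmetric function $k_R$, with values in $[0,1]$, equal to $1$ over the first set and to $0$ over the second.

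We now construct the measures. For a continuous, invariant family $\sigma$, define the continuous, invariant function
$$N\sigma(\theta):=\int k_2(\theta,\cdot)\,d\sigma_z.$$
Let $\chi\ge0$ be a continuous function on $\Theta$, compactly supported over the domain of a trivialization. Multiply the Lebesgue measure of this trivialization by $\chi$, and integrate the translates of the result against the Haar system. By properness, this yields a continuous, invariant family $\sigma$. The function $N\sigma$ has cocompact support, and is positive over every orbit which meets $\{\chi>0\}$.

Apply this to a locally finite cover of $\Theta/\mathcal G$, multiply each family by a small constant, and repeat each finitely many times. We obtain a locally finite sequence $(\sigma^j)$ of continuous, invariant families such that
$$N\sigma^j\le1,\qquad\sum_jN\sigma^j\ge1.$$
Let $\beta:[0,\infty[\,\to[0,1]$ be continuous, equal to $1$ over $[0,1]$ and to $0$ over $[2,\infty[$. Define
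$$m^0:=0,\qquad m^j:=m^{j-1}+\beta(Nm^{j-1})\,\sigma^j,\qquad m:=\lim_j m^j.$$
By local finiteness, $m$ is continuous and invariant.

Fix $\psi\in\Psi_z$ and a ball $B$ of unit radius. Since $k_2=1$ on pairs of points of $q_\psi^{-1}(B)$, each step adds mass at most $1$ to this set, and none is added once its mass reaches $2$. Its $m_z$-measure is thus at most $3$.

On the other hand, given $\theta$, there exists $\theta'$ such that $k_2(\theta,\theta')>0$ and $Nm(\theta')\ge1$. Indeed, otherwise the factor $\beta$ would equal $1$ at every step wherever $k_2(\theta,\cdot)>0$. We would then have $Nm(\theta)=\sum_jN\sigma^j(\theta)\ge1$, and $\theta'=\theta$ would serve.

Thus (N1) holds for some $r$ and $\Lambda$ depending only on $K$. Upon increasing $\Lambda$, (N2) holds with $k:=k_{4r}$. $\square$

**Proof of Theorem 1.3:** Let $\Psi_z$ be the set of all $\psi$ such that $\psi\circ\rho(g)^{-1}$ is $K$-quasisymmetric for every arrow $g$ with source $z$. This family is invariant, $\Psi_z$ contains the identity, and its elements are $K$-quasisymmetric. This proves (Q1), with a constant depending only on $K$, as well as the existence of a limit in (Q2). Since the source map is open, every arrow with source $z$ is a limit of arrows with sources $z_n$, so that this limit lies in $\Psi_z$. The result follows by Lemma 4.2, upon taking $f_z$ to be the normalized coordinate. $\square$

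**4.2 - Cocompact actions.** We now show that every cocompact convergence action preserves a quasisymmetric structure. The idea of defining distances by counting nested annuli is due to Bowditch [4]. Recall that a metric arc has *bounded turning* whenever the diameter of each subarc is at most a constant times the distance between its end points. It is *doubling* whenever every ball is covered by a bounded number of balls of half the radius.

**Theorem 4.3, Tukia & Väisälä [24]**

*Every doubling metric arc of bounded turning admits a homeomorphism $\psi$ onto a real interval such that $|\psi(x)-\psi(y)|\le\eta(t)|\psi(x)-\psi(z)|$ whenever $d(x,y)\le t\,d(x,z)$. Here $\eta$ is a homeomorphism of $[0,\infty[$ which only depends on the constants.*

Let $\ell$ be an oriented topological line. Intervals will be compact and non-trivial. Suppose that, for every interval $I$, we are given an increasing homeomorphism $h_I:\ell\to\mathbb R$ such that $h_I(I)=[0,1]$. We say that $J$ is *$R$-close* to $I$ whenever $h_I(J)$ is contained in $[-R,R]$ and has length at least $1/R$.

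**Lemma 4.4**

*Suppose that, for all $R$, there exists a compact subset $\mathcal K_R$ of $\mathrm{Homeo}(S)$ which contains $h_J\circ h_I^{-1}$ whenever $J$ is $R$-close to $I$. Then there exists a homeomorphism $\psi:\ell\to\mathbb R$ such that the normalizations of all the maps $\psi\circ h_I^{-1}$ lie in a compact subset of $\mathrm{Homeo}(S)$ which only depends on $(\mathcal K_R)$.*

**Proof:** All constants in this proof will only depend on $(\mathcal K_R)$ and on the parameters shown. By hypothesis, closeness is symmetric and transitive, up to changing $R$. Denote $J^+:=h_J^{-1}([-1,2])$, and write $J=[a,b]$ and $J^+=[a',b']$. We first establish two properties.

(a) If $J\supseteq I$ and $h_I(b)\le R$, then $h_I(b')\ge h_I(b)+c_R$, and likewise on the left. Indeed, we may suppose that $h_I(b')\le R+1$. The interval from the left end of $I$ to $b'$ is then close to both $I$ and $J$. Thus $J$, and therefore also $[b,b']$, is close to $I$.

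(b) Given $R$ and $\epsilon$, if $h_I(J)\subseteq[-R,R]$ is sufficiently short, then $h_I(J^+)$ has length less than $\epsilon$. Indeed, otherwise there exists $y\in[b,b']$, say, such that $h_I(y)=h_I(b)+\epsilon/3$. The interval $[a,y]$ is then close to both $I$ and $J$, and this bounds the length of $h_I(J)$ from below.

A *chain over $I$* is a sequence of intervals $J_1,\dots,J_n$ such that $I\subseteq J_1$ and $J_i^+\subseteq J_{i+1}$. By (a), its terms contain $h_I^{-1}([-R,R])$ after at most $C_R$ steps. Fix a large interval $I_0$. For $I\subseteq I_0$, let $n(I)\ge0$ be the greatest length of a chain over $I$ no term of which contains $I_0$. This number is finite, and is non-increasing in $I$. For subintervals of $I_0$,
$$J\text{ is }R\text{-close to }I\quad\Longrightarrow\quad|n(I)-n(J)|\le C_R.\tag{15}$$
Furthermore, for all $j$, there exists $\epsilon_j>0$ such that
$$J\subseteq I,\ \ |h_I(J)|\le\epsilon_j\quad\Longrightarrow\quad n(J)\ge n(I)+j.\tag{16}$$
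Indeed, by (b), if $\epsilon_j$ is small, then as many initial terms of $J,J^+,J^{++},\dots$ as we please have $h_I$-length less than $1$. These lie in $I^+$ and do not contain $I_0$. All but the last may be followed by those terms of a maximal chain over $I$ which contain $I^+$.

Consider the function $(a,b)\mapsto2^{-n([a,b])}$. If $a<b<c$, then one of $[a,b]$ and $[b,c]$ is $2$-close to $[a,c]$. By (15), this function is therefore a quasi-metric on $I_0$. Some fixed power of it is thus uniformly bilipschitz equivalent to a metric (see Proposition 14.5 of [12]). This metric has bounded turning, since $n$ is monotone. By (15) and (16), it induces the usual topology and is doubling.

Let $\psi$ be the increasing map given by Theorem 4.3. If $J$ is close to $I$, then so too is their convex hull, whose diameter is therefore comparable to that of $I$. Thus
$$J\text{ is }R\text{-close to }I\quad\Longrightarrow\quad C_R^{-1}\le|\psi(J)|/|\psi(I)|\le C_R.\tag{17}$$
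The constants do not depend on $I_0$. Normalize $\psi$ over a fixed interval and let $I_0$ exhaust $\ell$. By Helly's theorem, we obtain in the limit an increasing function $\psi$ whose increments satisfy (17) over the whole of $\ell$.

By (17), the increment of $\psi$ over each component of $J^+\setminus J$ is at least $c$ times its increment over $J$. Iterating this and using (b), we see that the normalized maps $\psi\circ h_I^{-1}$ are equicontinuous over compact sets. Applying it to $I,I^+,I^{++},\dots$, we see that they tend uniformly to $\pm\infty$ at $\pm\infty$. By (17) again, they are locally uniformly bounded and their inverses are equicontinuous. This completes the proof. $\square$

**Proof of Theorem 1.2:** Choose finitely many open subsets $W_i$ of $\Theta$ whose union meets every orbit, each with compact closure lying over the domain of a trivialization $\tau_i$. A *chart centred at* $\theta\in\Theta_z$ is a homeomorphism $\phi:E_z\to S$ which sends $\theta$ to $(0,1,\infty)$ and has the form $A\circ\tau_i\circ g$, where $A\in G$, $g\in\mathcal G$ and $g\theta\in W_i$. Observe that $A$ lies in a fixed compact set. Charts have the following two properties.

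(i) If $\phi$ and $\phi'$ are charts of the same fibre, centred at $\theta$ and $\theta'$, and if $\phi(\theta')$ lies in a given compact set of triples, then $\phi'\circ\phi^{-1}$ lies in a compact subset of $\mathrm{Homeo}(S)$. Indeed, $g\theta'$ and $g'\theta'$ then lie in compact subsets of $\Theta$, so that $g'g^{-1}$ lies in a compact subset of $\mathcal G$.

(ii) If $\theta_n\to\theta$, then every chart centred at $\theta$ is a limit of charts centred at $\theta_n$. Indeed, the source map and the sets $W_i$ are open.

Choose $e\in E_z$, and orient $\ell:=E_z\setminus\{e\}$. For $I=[a,b]$, let $h_I$ be a chart centred at $(a,b,e)$. By (i), Lemma 4.4 applies, and yields a homeomorphism $\psi:E_z\to S$.

Let $\phi$ be any chart of $E_z$. Two of the points $0$, $1$ and $\infty$ lie at a definite distance from $\phi(e)$. If $I$ is the interval bounded by their preimages, then $h_I\circ\phi^{-1}$ lies in a fixed compact set, by (i). There thus exists a compact subset $\mathcal K$ of $\mathrm{Homeo}(S)$, independent of $z$, which contains the normalization of $\psi\circ\phi^{-1}$ for every chart $\phi$ of $E_z$.

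Let $\Psi_z$ be the set of all $\psi$ with this last property. These sets are non-empty, and the family is invariant under $G$ and $\mathcal G$. For $\psi,\psi'\in\Psi_z$ and $A\in G$, the normalization of $\psi'\circ\psi^{-1}\circ A$ lies in $\mathcal K\circ\mathcal K^{-1}$, which proves (Q1). Property (Q2) follows from (ii) and the compactness of $\mathcal K$. The result now follows by Lemma 4.2. $\square$

**4.3 - Uniformization of laminations.** Suppose that an étale groupoid with torsion-free isotropy groups acts properly and cocompactly by isometries on a bundle of hyperbolic planes. Stabilizers are then finite, and hence trivial. The quotient map is therefore a local homeomorphism onto a compact, metrizable space, which thereby becomes a hyperbolic surface lamination. This applies to the bundle determined by the Möbius structures of Theorem 1.2, since $\Theta$ maps properly and equivariantly onto it.

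**Proof of Theorem 1.4:** For $x\in X$, let $\tilde\Sigma_x$ be the universal cover, based at $x$, of the leaf through this point. By compactness, these manifolds have uniformly bounded geometry. Using partitions of unity and centres of mass, we obtain uniformly Lipschitz, uniform quasi-isometries $q:\tilde\Sigma_x\to\mathbb H^2$ which send the base point to $o$.

Let $m$ be the volume measure. Let $k$ be a fixed continuous, compactly supported function of the distance, with values in $[0,1]$ and equal to $1$ up to a sufficiently large distance. Then $(\tilde\Sigma_x,m,k,q)$ is a network of a fixed type, and Theorem 3.1 yields continuous, uniform quasi-isometries $U_x$. By Item (2) of that theorem, up to composition with $G$, $U_x$ only depends on the riemannian manifold $\tilde\Sigma_x$. It is therefore equivariant under the deck group, and compatible with changes of base point.

The manifolds $\tilde\Sigma_x$ are the fibres of the source map of the fundamental groupoid of $X$. This groupoid is Hausdorff, since there are no vanishing cycles. By Reeb stability, every compact subset of a fibre thus has a product neighbourhood. Consequently, if $x_n\to x$, then $\tilde\Sigma_{x_n}\to\tilde\Sigma_x$ smoothly as pointed riemannian manifolds. By the Arzelà–Ascoli theorem, along a subsequence, the maps $q_n$ converge to a map with the same constants, and the networks converge. Item (3) of Theorem 3.1 now proves continuity up to $G$.

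To prove the second assertion, we remove this ambiguity locally. Choose three points of $\tilde\Sigma_x$ whose images under $U_x$ do not lie on a geodesic, and extend them continuously to nearby fibres. We require the first to be sent to $o$, the second to a fixed ray from $o$, and the third to a fixed side of the geodesic containing this ray.

We thus obtain a complete transversal $T$ over which $U_t$ is continuous in $t$. Let $\mathcal G$ be the étale groupoid of homotopy classes of leafwise paths with end points in $T$. Every arrow $g$ from $t$ to $t'$ identifies $\tilde\Sigma_t$ with $\tilde\Sigma_{t'}$, and the relation $U_{t'}\circ g=\rho(g)\circ U_t$ defines a continuous cocycle $\rho:\mathcal G\to G$.

Since the $U_t$ are uniform quasi-isometries, the arrows which move a given compact subset of $T\times\mathbb H^2$ so as to meet itself have bounded length. The action on $T\times\mathbb H^2$ is therefore proper. It is cocompact, since every point of $X$ lies at bounded leafwise distance from a fixed compact subset of $T$. Its quotient $Y$ is thus a compact hyperbolic surface lamination. The leaves of both $X$ and $Y$ correspond to the orbits of $\mathcal G$ in $T$, and the maps $p\mapsto[t,U_t(p)]$ descend to the desired map $X\to Y$. $\square$

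**4.4 - Nielsen realization.** Let $(X,g)$ be a compact hyperbolic surface lamination. Let $E_x$ be the ideal boundary of $\tilde\Sigma_x$, which we identify with the unit tangent circle at $x$. We call a family of Möbius structures on $E$ *parallel* whenever it is invariant under changes of base point along leafwise paths. The metric $g$ defines such a family $s_0$.

The lifts $\tilde\Sigma_x\to\tilde\Sigma_{\phi(x)}$ of a leafwise diffeomorphism $\phi$ are uniformly bilipschitz and continuous in $x$. They thus induce a homeomorphism of $E$ which is uniformly quasisymmetric on fibres. By compactness, an isotopy along the leaves moves points by a bounded distance, and so only alters this homeomorphism by changes of base point. The mapping class group therefore acts on the set of continuous, parallel families.

**Proof of Theorem 1.5:** Let $\Phi$ be the finite subgroup. For $\phi\in\Phi$, denote $s_\phi:=\phi^*s_0$. The coordinates of these finitely many families together form a quasisymmetric structure $\Psi$.

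Each $s_\phi$ determines a measure $m_\phi$ on the fibres of $\Theta$, by pulling back a fixed $G$-invariant measure on triples. It also determines the distance $d_\phi$ between the centres of two ideal triangles. Let $\beta$ be a continuous function with values in $[0,1]$, equal to $1$ over $[0,4]$ and to $0$ over $[5,\infty[$. Define
$$m:=\sum_{\phi\in\Phi}m_\phi,\qquad k:=\max_{\phi\in\Phi}\beta(d_\phi).$$
These satisfy the hypotheses of Lemma 4.1, with $r=1$. The data $\Psi$, $m$ and $k$ are preserved by changes of base point and by representatives of elements of $\Phi$. We thus obtain a continuous, parallel, $\Phi$-invariant family $s$ which is uniformly quasisymmetric with respect to $s_0$.

Extend the coordinates of $s$ to diffeomorphisms $(\tilde\Sigma_x,g)\to\mathbb H^2$ by the Douady–Earle construction, and pull back the metric. By naturality and continuity, this defines a leafwise hyperbolic metric $g'$ on $X$ whose family of Möbius structures is $s$.

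Let $\phi$ represent an element of $\Phi$. Since it preserves $s$, each of its lifts has the same boundary values as a unique $g'$-isometry. These isometries are continuous in $x$ and compatible with changes of base point. They thus define a leafwise smooth, locally isometric map $\phi':X\to X$ which only depends on the class of $\phi$. By uniqueness, $\phi\mapsto\phi'$ preserves composition and the identity, so that it defines an isometric action of $\Phi$.

It remains to show that $h:=(\phi')^{-1}\circ\phi$ is isotopic to the identity along the leaves. By construction, $h$ preserves every leaf, and has lifts whose boundary values are the identity. For $t\in[0,1]$, let $g_t$ be the leafwise hyperbolic metric conformal to $(1-t)g'+t\,h^*g'$. By Candel's theorem, applied to $X\times[0,1]$, it depends continuously on $t$.

The Douady–Earle extensions $(\tilde\Sigma_x,g')\to(\tilde\Sigma_x,g_t)$ of the identity of $E_x$ descend to a continuous path $(e_t)$ of leafwise diffeomorphisms which moves points along the leaves. We have $e_0=\mathrm{Id}$. Since $h^{-1}$ is an isometry from $g'$ to $g_1=h^*g'$ with trivial boundary values, we also have $e_1=h^{-1}$. Thus $\phi'$ represents the same mapping class as $\phi$, and this completes the proof. $\square$

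## 5 - Bibliography.

[1] Alvarez S., Smith G., Earthquakes and graftings of hyperbolic surface laminations, *Int. Math. Res. Not.*, no. 4, (2022), 2824–2860

[2] Bonahon F., The geometry of Teichmüller space via geodesic currents, *Invent. Math.*, **92**, (1988), 139–162

[3] Bonahon F., Šarić D., A Thurston boundary for infinite-dimensional Teichmüller spaces, *Math. Ann.*, **380**, (2021), 1119–1167

[4] Bowditch B. H., A topological characterisation of hyperbolic groups, *J. Amer. Math. Soc.*, **11**, (1998), 643–667

[5] Candel A., Uniformization of surface laminations, *Ann. Sci. École Norm. Sup.*, **26**, (1993), 489–516

[6] Casson A., Jungreis D., Convergence groups and Seifert fibered 3-manifolds, *Invent. Math.*, **118**, (1994), 441–456

[7] Deroin B., Nonrigidity of hyperbolic surfaces laminations, *Proc. Amer. Math. Soc.*, **135**, (2007), 873–881

[8] Doob J. L., Boundary properties of functions with finite Dirichlet integrals, *Ann. Inst. Fourier*, **12**, (1962), 573–621

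[9] Douady A., Earle C. J., Conformally natural extension of homeomorphisms of the circle, *Acta Math.*, **157**, (1986), 23–48

[10] Gabai D., Convergence groups are Fuchsian groups, *Ann. of Math.*, **136**, (1992), 447–510

[11] Gardiner F. P., Schiffer's interior variation and quasiconformal mapping, *Duke Math. J.*, **42**, (1975), 371–380

[12] Heinonen J., *Lectures on analysis on metric spaces*, Universitext, Springer-Verlag, (2001)

[13] Hensel S., Sapir J., A projection from filling currents to Teichmüller space, arXiv:2109.14768

[14] Hinkkanen A., The structure of certain quasisymmetric groups, *Mem. Amer. Math. Soc.*, **83**, no. 422, (1990)

[15] Kerckhoff S. P., The Nielsen realization problem, *Ann. of Math.*, **117**, (1983), 235–265

[16] Kosenko P., Tiozzo G., Singularity of harmonic measure for finitely supported random walks, arXiv:2609.19115

[17] Markovic V., Quasisymmetric groups, *J. Amer. Math. Soc.*, **19**, (2006), 673–715

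[18] Markovic V., Šarić D., Teichmüller mapping class group of the universal hyperbolic solenoid, *Trans. Amer. Math. Soc.*, **358**, (2006), 2637–2650

[19] Naïm L., Sur le rôle de la frontière de R. S. Martin dans la théorie du potentiel, *Ann. Inst. Fourier*, **7**, (1957), 183–281

[20] Renault J., *A groupoid approach to $C^*$-algebras*, Lecture Notes in Mathematics, **793**, Springer-Verlag, (1980)

[21] Sullivan D., Linking the universalities of Milnor–Thurston, Feigenbaum and Ahlfors–Bers, in *Topological methods in modern mathematics*, Publish or Perish, (1993), 543–564

[22] Thurston W. P., Earthquakes in two-dimensional hyperbolic geometry, in *Low-dimensional topology and Kleinian groups*, London Math. Soc. Lecture Note Ser., **112**, (1986), 91–112

[23] Tukia P., Homeomorphic conjugates of Fuchsian groups, *J. Reine Angew. Math.*, **391**, (1988), 1–54

[24] Tukia P., Väisälä J., Quasisymmetric embeddings of metric spaces, *Ann. Acad. Sci. Fenn. Ser. A I Math.*, **5**, (1980), 97–114

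[25] Wolpert S., An elementary formula for the Fenchel–Nielsen twist, *Comment. Math. Helv.*, **56**, (1981), 132–135
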